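\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumerate}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\GG}{\mathcal G}
\newcommand{\Cont}{\mathrm{Cont}_0}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\id}{\mathrm{id}}
\renewcommand{\H}{\mathrm H}
\newtheorem{thm}{\sc Theorem}[section]
\newtheorem{cor}[thm]{\sc Corollary}
\newtheorem{lem}[thm]{\sc Lemma}
\newtheorem{prop}[thm]{\sc Proposition}
\newtheorem{rem}[thm]{\sc Remark}
\numberwithin{equation}{section}

\title{Quasimorphisms on contactomorphism groups of lens spaces and divisibility of the Euler class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct nonzero homogeneous quasimorphisms on the identity component of the contactomorphism group of certain lens spaces, in every odd dimension at least five. The previously known examples live on the universal cover of this group and do not descend. Ours are differences of nonlinear Maslov indices attached to two primes dividing the Euler class. They are $C^0$-continuous and extend to contact homeomorphisms.
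\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $n,m\geq2$ be integers. Let $S\subset\C^n$ be the unit sphere with its standard contact form $\alpha$, scaled so that the Reeb flow is $R_t=e^{2\pi it}$. The Hopf map $\wp:S\to\CP^{n-1}$ satisfies $d\alpha=\wp^*\omega$, where lines have $\omega$-area one. The lens space
\[
\Sigma_m:=S/\Z_m
\]
is the prequantization space over $\CP^{n-1}$ with Euler class $-m[\omega]$. We write $\Cont(\Sigma_m)$ for the identity component of its contactomorphism group, $\GG_m$ for the universal cover of this group, and $\overline{\Cont}(\Sigma_m)$ for its closure in the homeomorphism group of $\Sigma_m$.

A real function $\theta$ on a group is a quasimorphism if its defect $\sup|\theta(gg')-\theta(g)-\theta(g')|$ is finite. It is homogeneous if $\theta(g^k)=k\theta(g)$ for all $k\in\Z$. A homogeneous quasimorphism is conjugation invariant, bounded on commutators, and additive on commuting elements.

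Can the group $\Cont$ of a closed contact manifold carry a nonzero homogeneous quasimorphism? Since Givental's work \cite{Giv90}, quasimorphisms have been found on the universal covers of several such groups. They are positive on a loop of Reeb transformations and so do not descend. As far as we know, the question has remained open for every closed contact manifold not already known to have a negative answer. We answer it affirmatively.

Our starting point is an idea of Albers and Kang \cite{AK23}. Their Floer Gysin sequence traces the rigidity of a prequantization space to the divisibility of its Euler class. For $\Sigma_m$ their invariant is $\Z_m$ in each odd degree, so it has one primary component for each prime dividing $m$. We compare these primes with each other. Each prime gives a nonlinear Maslov index. A Gysin sequence shows that all these indices nearly agree close to the identity. On the other hand, the normal bundle of a hypersurface of degree $p$ becomes trivial on $\Sigma_p$, and this separates $p$ from the other primes. We work with generating functions and need no Floer theory.

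\subsection*{Quasimorphisms on the contactomorphism group}

For each prime $p$ dividing $m$, Section \ref{sec:gf} provides a homogeneous quasimorphism $\mu_p:\GG_m\to\R$.

\begin{thm}\label{thm:main}
Let $p$ and $q$ denote prime divisors of $m$.
\begin{enumerate}[(a)]
\item The difference $\mu_q-\mu_p$ descends to a homogeneous quasimorphism
\[
\theta_{q,p}:\Cont(\Sigma_m)\longrightarrow\R\,.
\]
\item The map $\theta_{q,p}$ is $C^0$-continuous. It extends to a continuous homogeneous quasimorphism on $\overline{\Cont}(\Sigma_m)$.
\item If $\varphi$ is the time-one map of a contact Hamiltonian $h_t$ with respect to $\alpha$, then
\[
|\theta_{q,p}(\varphi)|\leq n\int_0^1(\max h_t-\min h_t)\,dt\,.
\]
If all $h_t$ are supported in a compact set which is displaced by an element of $\Cont(\Sigma_m)$, then $\theta_{q,p}(\varphi)=0$.
\item Let $q$ be the largest prime divisor of $m$. Then the quasimorphisms $\theta_{q,p}$ with $p<\min\{n,q\}$ are linearly independent.
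\end{enumerate}
\end{thm}

Parts (a), (b), and (c) are proved in Section \ref{sec:compare}, and part (d) in Section \ref{sec:hyper}. The next two corollaries follow at once.

\begin{cor}
Suppose that $m$ has at least two prime divisors and that the smallest is less than $n$. This holds for $m=6$ and all $n\geq3$. Then $\Cont(\Sigma_m)$ has a nonzero homogeneous quasimorphism. The commutator length, the fragmentation norm with respect to displaceable sets, and the Hofer norm of \cite{She17} are unbounded on $\Cont(\Sigma_m)$. The group $\overline{\Cont}(\Sigma_m)$ is not uniformly perfect and has no dense conjugacy class.
\end{cor}

\begin{cor}
For every $k$ there is a closed contact manifold whose group $\Cont$ carries $k$ linearly independent $C^0$-continuous homogeneous quasimorphisms.
\end{cor}

\begin{rem}
$ $
\begin{enumerate}[(a)]
\item The nonlinear Maslov index on $\mathbb{RP}^{2n-1}$ is due to Givental \cite{Giv90}, see also \cite{BS07}. Granja, Karshon, Pabiniak, and Sandon \cite{GKPS21} extended it to lens spaces, and $\mu_p$ is a version of their quasimorphism. Other quasimorphisms on universal covers appear in \cite{BZ15,Zap20}, and a Floer theoretic analogue of the index in \cite{CKZ26}. Sections \ref{sec:index} and \ref{sec:gf} adapt arguments from \cite{Giv90,The98,BS07,GKPS21,All22,AAS24}. We give proofs because we need an exact triangle inequality.

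\item The group $\Cont$ is perfect \cite{Ryb10}. For a closed manifold of odd dimension, the identity component of the diffeomorphism group is even uniformly perfect \cite{BIP08,Tsu08}, so it has no nonzero homogeneous quasimorphism. The contactomorphism group of the standard sphere has none either \cite{FPR18}. We refer to \cite{CS15,FPR18} for conjugation invariant norms on contactomorphism groups and to \cite{SS24} for conjugacy classes of contact homeomorphisms.

\item In Hamiltonian dynamics, Kawamoto \cite{Kaw22} obtained $C^0$-continuous quasimorphisms as differences of spectral ones. The dependence of spectral invariants of $\CP^n$ on the coefficients is studied in \cite{KS23}. Our use of $\Phi\times\Phi^{-1}$ in Proposition \ref{prop:C0} is modelled on \cite{BHS21}. The additional difficulty here is that $C^0$-smallness gives no control on the conformal factor.

\item Our method gives nothing in dimension three or when $m$ is a prime power. We do not know whether the space of homogeneous quasimorphisms on $\Cont(\Sigma_m)$ is infinite dimensional.
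\end{enumerate}
\end{rem}

\section{Cohomological index and Gysin sequence}\label{sec:index}

In this section $p$ is a prime and cohomology has coefficients in $\F_p$. The ring $\H^*(B\Z_p)$ has dimension one in each nonnegative degree. Let $u\in\H^2(B\Z_p)$ be the Euler class of the standard character. Multiplication by $u$ is injective, and the Bockstein of a generator in degree $2j-1$ is a nonzero multiple of $u^j$.

Let $W$ be a Hermitian vector space on which $\Z_p$ acts by scalars. For an invariant open cone $A\subset W\setminus\{0\}$ we set
\[
\ind_p(A):=\min\{j\geq0\mid u^j=0\text{ in }\H^*(A/\Z_p)\}\,.
\]

\begin{lem}\label{lem:sets}
Let $A$ and $A'$ be invariant open cones.
\begin{enumerate}[(a)]
\item If there is an equivariant map $A\to A'$, then $\ind_p(A)\leq\ind_p(A')$. Moreover $\ind_p(W\setminus\{0\})=\dim_\C W$.
\item We have $\ind_p(A\cup A')\leq\ind_p(A)+\ind_p(A')$. The index of an increasing union is the maximum of the indices.
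\item If $A,A'\subset W$ are disjoint, then $\ind_p(A)+\ind_p(A')\leq\dim_\C W+1$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (a) is clear. Part (b) follows from the relative cup product and from the fact that a class with field coefficients vanishes if it vanishes on all compact subsets.

For (c), let $M=\dim_\C W$ and $a=\ind_p(A)\geq1$. We intersect with the unit sphere and work in its quotient, a lens space of dimension $2M-1$. There is a cycle in $A/\Z_p$ on which $u^{a-1}$ is nonzero. Its Poincar\'e dual is a generator in degree $2(M-a+1)-1$ which vanishes on $A'/\Z_p$. Applying the Bockstein shows that $u^{M-a+1}$ vanishes there too.
\end{proof}

We call a continuous function $F:W\to\R$ conical if it is $\Z_p$-invariant and $F(tw)=t^2F(w)$ for $t\geq0$. We write
\[
A_F:=\{F>0\}\,,\qquad \ind_p(F):=\ind_p(A_F)\,.
\]
For a Hermitian form, this is the number of positive eigenvalues.

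\begin{lem}\label{lem:functions}
Let $F$ and $F'$ be conical functions on $W$ and $W'$.
\begin{enumerate}[(a)]
\item The pair $(W\times W',A_{F\oplus F'})$ has the same homology and equivariant cohomology as $(W,A_F)\times(W',A_{F'})$.
\item We have $\ind_p(F\oplus F')\leq\ind_p(F)+\ind_p(F')$, with equality if $F'$ is a nondegenerate Hermitian form.
\item If $P\subset W$ is a complex subspace of codimension $k$, then $\ind_p(F)\leq\ind_p(F|_P)+k$.
\item Let $F_s$, $s\in[0,1]$, be a $C^1$-continuous family of conical $C^1$-functions with no critical point except $0$. Then the sets $A_{F_s}$ are equivariantly homotopy equivalent, and their integral homology is finitely generated.
\end{enumerate}
\end{lem}
\begin{proof}
The set $A_{F\oplus F'}$ is covered by its intersections with $A_F\times W'$ and $W\times A_{F'}$. Scaling the second variable retracts both $A_F\times W'$ and its intersection with $A_{F\oplus F'}$ onto $A_F\times\{0\}$. The same holds with the variables exchanged, and $A_F\times A_{F'}\subset A_{F\oplus F'}$. The Mayer--Vietoris sequence proves (a).

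The same cover gives the inequality in (b). The kernel of $\H^*(B\Z_p)\to\H^*(A_F/\Z_p)$ is the image of $\H^*_{\Z_p}(W,A_F)$. If $F'$ is nondegenerate with $k$ positive eigenvalues, then by (a) and the Thom isomorphism, adding $F'$ multiplies this image by $u^k$. This gives the equality.

For (c), let $\mathrm{pr}$ be the orthogonal projection to $P$. Then $A_F$ is covered by $\mathrm{pr}^{-1}(A_{F|_P})$ and $W\setminus P$, and the latter maps to $P^\perp\setminus\{0\}$.

In (d), zero is a regular value of each $F_s$ on the unit sphere, by homogeneity. So $A_{F_s}$ has the homotopy type of a compact manifold with boundary. A smooth invariant vector field transverse to the zero level of $F_{s_0}$ is also transverse to that of $F_s$ for $s$ near $s_0$. Its flow gives the homotopy equivalences.
\end{proof}

\begin{lem}\label{lem:gysin}
Suppose that $\H_*(W,A_F;\Z)$ is a single copy of $\Z$ in degree $k$. Then $\ind_p(F)=\lceil k/2\rceil$.
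\end{lem}
\begin{proof}
The module $\H^*_{\Z_p}(W,A_F)$ is free over $\H^*(B\Z_p)$ on one generator of degree $k$. The exact sequence of the pair is therefore a Gysin sequence
\[
\H^{j-k}(B\Z_p)\stackrel{\cup e}{\longrightarrow}\H^j(B\Z_p)\longrightarrow\H^j(A_F/\Z_p)\,.
\]
The last group vanishes for large $j$, so $\cup e$ is onto for large $j$. Hence $e\neq0$, and $k$ is even if $p$ is odd. The image of $\cup e$ then consists of all classes of degree at least $k$.
\end{proof}

\section{Generating functions and nonlinear Maslov indices}\label{sec:gf}

Let $\langle\cdot,\cdot\rangle$ be the Euclidean inner product on $\C^n$ and $\omega_0=\langle i\cdot,\cdot\rangle$. A contact isotopy of $\Sigma_m$ starting at the identity lifts to a path $\Phi_t$ of $\Z_m$-equivariant symplectomorphisms of $\C^n\setminus\{0\}$ which are homogeneous of degree one. A contact Hamiltonian $h_t$ corresponds to the Hamiltonian $H_t=\pi|z|^2h_t$, with vector field $i\nabla H_t$. We set $\Phi_t(0)=0$.

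Thus $g\in\GG_m$ is a homotopy class of such paths with fixed endpoint $\Phi=\Phi_1$. We call $g$ regular if $\Phi$ fixes only the origin. The class of $t\mapsto R_{at}$ is denoted by $R_a$. For $p\mid m$ there is a natural homomorphism $\GG_m\to\GG_p$. We define all indices on $\GG_p$ and pull them back to $\GG_m$.

For each $g$, the element $R_ag$ is regular for almost all $a$. Indeed, $\Phi$ preserves the one-form $\omega_0(z,dz)$. So if $\Phi(z)=e^{-2\pi ia}z$ with $z\neq0$, then $z$ is a critical point of the argument of the Hermitian product of $\Phi(z)$ and $z$. The claim follows from Sard's theorem.

\subsection{Broken trajectories}\label{sec:broken}

We call a map $\Psi$ as above small if it lies in a fixed small $C^1$-neighborhood of the identity. Then $z\mapsto\frac12(z+\Psi(z))$ is a diffeomorphism of $\C^n\setminus\{0\}$. There is a conical $C^1$-function $f$, smooth away from $0$, such that
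\[
z'=\Psi(z)\quad\Longleftrightarrow\quad z'-z=i\nabla f\big(\tfrac{z+z'}2\big)\,.
\]
By homogeneity,
\begin{equation}\label{eq:f}
f\big(\tfrac{z+\Psi(z)}2\big)=\tfrac12\,\omega_0(z,\Psi(z))\,.
\end{equation}
The function of $\Psi^{-1}$ is $-f$, and the function of $R_a$ is $\tan(\pi a)|w|^2$.

Given $g$, choose a representing path and a subdivision $0=t_0\leq\dots\leq t_N=1$ with $N$ odd, such that $\Phi_t\Phi_s^{-1}$ is small whenever $s$ and $t$ lie in one interval. Let $f_j$ be the function of the step $\Psi_j=\Phi_{t_j}\Phi_{t_{j-1}}^{-1}$. On $(\C^n)^N$ we define
\begin{equation}\label{eq:F}
F(w):=\sum_{j=1}^Nf_j(w_j)+Q_N(w)\,,\qquad Q_N(w):=2\sum_{j<k}(-1)^{j+k}\omega_0(w_j,w_k)\,.
\end{equation}
Since $N$ is odd, there are unique $v_j$, $j\in\Z/N$, with $v_j+v_{j+1}=2w_j$. A direct computation gives
\begin{equation}\label{eq:crit}
\nabla_{w_j}F=\nabla f_j(w_j)+i(v_{j+1}-v_j)\,.
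\end{equation}
So $w$ is critical if and only if $v_{j+1}=\Psi_j(v_j)$ for all $j$. Critical points of $F$ thus correspond to fixed points of $\Phi$. At a nonzero critical point all $w_j$ are nonzero, so $F$ is smooth nearby.

We need two identities. Reversing the order of the variables turns $Q_N$ into $-Q_N$. Moreover, for odd $N$ and $N'$ and for $x\in\C^n$,
\begin{equation}\label{eq:split}
Q_{N+1+N'}(w,x,w')=Q_N(w)+Q_{N'}(w')-2\omega_0(x-v,v'-v)\,,
\end{equation}
where $v=w_1-w_2+\dots+w_N$ and $v'$ is the same alternating sum for $w'$.

\subsection{The index and its homogenization}

\begin{prop}\label{prop:nu}
The integer
\[
\nu_p(g):=\ind_p(F)-\tfrac12n(N-1)
\]
depends only on $g\in\GG_p$ and has the following properties.
\begin{enumerate}[(a)]
\item It is constant along paths of regular elements. Moreover $\nu_p(R_{-\eta}g)=\nu_p(g)$ for all small $\eta>0$.
\item We have $\nu_p(g)+\nu_p(g')-(n+1)\leq\nu_p(g'g)\leq\nu_p(g)+\nu_p(g')$.
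\item We have $\nu_p(R_a)=n\lceil a\rceil$ and $\nu_p(R_1g)=\nu_p(g)+n$.
\end{enumerate}
\end{prop}
\begin{proof}
Append two identity steps. By \eqref{eq:split} with $N'=1$, this adds to $F$ a nondegenerate Hermitian form with $n$ positive eigenvalues, after a linear change of variables. By Lemma \ref{lem:functions}.(b), the value of $\nu_p$ is unchanged.

After appending identity steps, a subdivision can be moved continuously to any of its refinements. Any two subdivisions have a common refinement, and a homotopy of paths admits a common subdivision. Hence any two choices for $g$ are joined by a family of tuples of steps with constant composition $\Phi$ and with last step the identity. Replace this last step by $R_{-\eta}$, where $R_{-\eta}g$ is regular. By Lemma \ref{lem:functions}.(d), the index is constant along the new family. As $\eta\downarrow0$, the sets $\{F-\tan(\pi\eta)|w_N|^2>0\}$ increase to $A_F$. Lemma \ref{lem:sets}.(b) now shows that $\nu_p$ is well defined and gives the second claim in (a). The first claim is Lemma \ref{lem:functions}.(d).

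For (b), use the steps of $g$, then an identity step, then the steps of $g'$. By \eqref{eq:split}, the resulting function restricts to $F\oplus F'$ on the subspace $\{x=v\}$, which has codimension $n$. Its index is therefore at most $\ind_p(F)+\ind_p(F')+n$. This is the upper bound. The inverse steps in reverse order represent $g^{-1}$ and give the function $-F$. Lemma \ref{lem:sets}.(c) yields
\[
\nu_p(g)+\nu_p(g^{-1})\leq nN+1-n(N-1)=n+1\,.
\]
Together with $\nu_p(g)\leq\nu_p(g'^{-1})+\nu_p(g'g)$, this gives the lower bound.

For (c), take $N$ equal steps, so that $F=\tan(\pi a/N)|w|^2+Q_N$. The eigenvalues of this form increase strictly with $a$. Its kernel has dimension $n$ if $a\in\Z$ and is trivial otherwise. Since $Q_N$ is equivalent to $-Q_N$, it has $\frac12n(N-1)$ positive eigenvalues. Hence $\nu_p(R_a)=n\lceil a\rceil$. The last identity follows from the upper bound in (b), applied with $R_1$ and with $R_{-1}$.
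\end{proof}

By Proposition \ref{prop:nu}.(b), the limit $\mu_p(g):=\lim_{k\to\infty}\nu_p(g^k)/k$ exists and is a homogeneous quasimorphism. It satisfies
\begin{equation}\label{eq:mu}
\nu_p-(n+1)\leq\mu_p\leq\nu_p\,,\qquad\mu_p(R_a)=na\,.
\end{equation}

\begin{prop}\label{prop:mu}
Let $g\in\GG_p$ be generated by the contact Hamiltonian $h_t$.
\begin{enumerate}[(a)]
\item We have $n\int_0^1\min h_t\,dt\leq\mu_p(g)\leq n\int_0^1\max h_t\,dt$.
\item Suppose that all $h_t$ are supported in a compact invariant set $K\subset S$ which is displaced by some $\psi\in\GG_p$. Then $\mu_p(g)=0$.
\end{enumerate}
\end{prop}
\begin{proof}
For a path $\Psi_t$ of small maps with Hamiltonian $H_t$, differentiating \eqref{eq:f} gives
\[
(\partial_tf_t)\big(\tfrac{z+\Psi_t(z)}2\big)=H_t(\Psi_t(z))\,.
\]
So a small step generated by a nonpositive Hamiltonian has $f\leq0$ and $\nu_p=0$. By subadditivity, $\nu_p\leq0$ on every element generated by a nonpositive Hamiltonian. If $c>\int_0^1\max h_t\,dt$, then $R_{-c}g$ is such an element, and so $\nu_p(g)\leq n\lceil c\rceil$. Applying this to the powers of $g$ and $g^{-1}$ proves (a).

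For (b), compose $\psi$ with a small $R_a$ to make it regular. If $g'$ is supported in $K$, then every fixed point of $g'\psi$ lies outside the cone over $K$ and is fixed by $\psi$. So $g'\psi$ is regular. Proposition \ref{prop:nu}.(a) gives $\nu_p(g^k\psi)=\nu_p(\psi)$ for all $k$, and hence $\mu_p(g)=0$.
\end{proof}

\section{Comparing two primes}\label{sec:compare}

In this section, $p$ and $q$ are prime divisors of $m$.

\subsection{Contactomorphisms close to the identity}

The hypothesis of the next proposition concerns only the endpoint of the path. It allows arbitrary conformal factors.

\begin{prop}\label{prop:C0}
Suppose that the endpoint $\Phi$ of $g\in\GG_m$ satisfies $\langle\Phi(z),z\rangle>0$ for all $z\neq0$. Then $\nu_p(R_{1/2}g)=\nu_q(R_{1/2}g)$, and
\[
|\mu_p(g)-\mu_q(g)|\leq2n+1\,.
\]
\end{prop}
\begin{proof}
We use \eqref{eq:F} on $\C^n\times\C^n$, with steps that are either products of two small maps or small unitary maps. The functions of these steps are $C^1$, and \eqref{eq:crit} still identifies critical points with fixed points of the composition.

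Let $J(z_1,z_2)=(-z_2,z_1)$. For $s\in[0,1]$ and $\vartheta\in[\frac\pi2,\pi]$, consider the path $t\mapsto\Phi_{st}\times\Phi_{st}^{-1}$ followed by the path $t\mapsto e^{t\vartheta J}$. With a common fine subdivision we obtain functions $F_{s,\vartheta}$, associated with the maps
\[
e^{\vartheta J}\circ(\Phi_s\times\Phi_s^{-1})\,.
\]
We claim that these maps fix only the origin if $\vartheta=\frac\pi2$ or $s=1$.

If $\vartheta=\frac\pi2$, a fixed point satisfies $z_2=\Phi_s(z_1)$ and $z_1=-\Phi_s^{-1}(z_2)=-z_1$, so it is zero. If $s=1$, let $z\neq0$ be fixed and put $y=(\Phi(z_1),\Phi^{-1}(z_2))$. The hypothesis holds for $\Phi^{-1}$ as well, so $\langle z,y\rangle>0$. But $z=e^{\vartheta J}y$ gives $\langle z,y\rangle=\cos\vartheta\,|y|^2\leq0$. This proves the claim.

Next, $J$ is conjugate in the connected group $U(2n)$ to $\mathrm{diag}(i,-i)$. Conjugation deforms the path $e^{t\pi J}$ into $R_{t/2}\times R_{-t/2}$ and keeps the endpoint equal to $-\id$. This deforms $F_{1,\pi}$ into a direct sum $F\oplus F'$, where $F:W\to\R$ is a function \eqref{eq:F} for $R_{1/2}g$.

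Altogether, $F\oplus F'$ is joined to the nondegenerate quadratic form $F_{0,\pi/2}$ through functions without nonzero critical points. By Lemma \ref{lem:functions}.(a) and (d) and the K\"unneth formula,
\[
\H_*(W,A_F;\F)\otimes\H_*(W',A_{F'};\F)
\]
has dimension one for every field $\F$. The same is then true of its first factor. Since $\H_*(W,A_F;\Z)$ is finitely generated, it is a single copy of $\Z$. Lemma \ref{lem:gysin} gives $\ind_p(F)=\ind_q(F)$.

Finally, Proposition \ref{prop:nu} gives $\nu_p(g)\leq\nu_p(R_{1/2}g)\leq\nu_p(g)+n$, and likewise for $q$. The estimate follows from \eqref{eq:mu}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}.(a), (b), and (c)]
Let $\gamma$ lie in the kernel of $\GG_m\to\Cont(\Sigma_m)$. Its endpoint is a scalar in $\Z_m$, so $\gamma^{mk}$ has endpoint $\id$ for all $k$. By Proposition \ref{prop:C0} and homogeneity, $\mu_q(\gamma)=\mu_p(\gamma)$. The kernel is central, so $\mu_q-\mu_p$ descends. This proves (a), and (c) follows from Proposition \ref{prop:mu}.

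Write $\theta=\theta_{q,p}$ and let $D$ be its defect. If $\varphi\in\Cont(\Sigma_m)$ is sufficiently $C^0$-close to the identity, one of its lifts to $S$ moves every point by less than $\frac\pi2$. Every lift is the endpoint of an element of $\GG_m$ above $\varphi$, because the $R_{j/m}$ lie in the kernel. So $|\theta(\varphi)|\leq2n+1$.

We conclude by an argument of Shtern, see \cite{EPP12}. Suppose that $\varphi_j\in\Cont(\Sigma_m)$ converges in the homeomorphism group. For fixed $k$, the maps $\varphi_i^k\varphi_j^{-k}$ converge to the identity as $i,j\to\infty$. Hence, for large $i$ and $j$,
\[
k\,|\theta(\varphi_i)-\theta(\varphi_j)|\leq2n+1+D\,.
\]
Thus $\theta(\varphi_j)$ converges for every such sequence, and $\theta$ has a continuous extension to the closure. By density, the extension is a homogeneous quasimorphism. This proves (b).
\end{proof}

\subsection{Clean fixed point sets}

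\begin{lem}\label{lem:clean}
Let $g\in\GG_m$. Suppose that the nonzero fixed points of $\Phi$ form the cone over a closed connected submanifold $C\subset S$, and that the tangent spaces of this cone equal $\ker(d\Phi-\id)$. Suppose also that $\nu_p(R_\eta g)>\nu_p(g)$ and $\nu_q(R_\eta g)>\nu_q(g)$ for all small $\eta>0$. Then $|\nu_p(g)-\nu_q(g)|<n$.
\end{lem}
\begin{proof}
Choose $F$ with last step the identity and restrict it to the unit sphere. Its critical set at level zero is a copy of $C$. Linearizing \eqref{eq:crit} shows that this critical manifold is Morse--Bott. In particular, zero is an isolated critical value. Let $d$ be the number of positive eigenvalues of the real Hessian along $C$. For small $c>0$, the set $\{F>c\}$ is equivariantly homotopy equivalent to $\{F>0\}$, and $\{F>-c\}$ is obtained from it by attaching a disk bundle of rank $d$ over $C$.

The function of $R_\eta g$ is $F+\tan(\pi\eta)|w_N|^2$, which is at most $F+c$ for small $\eta$. Put $j=\ind_p(F)$. By hypothesis, $u^j$ vanishes on $\{F>c\}/\Z_p$ but not on $\{F>-c\}/\Z_p$. The relative cohomology is therefore nonzero in degree $2j$, so
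\[
d\leq2\,\ind_p(F)\leq d+2n-1\,.
\]
The same bounds hold for $q$.
\end{proof}

\section{Hypersurfaces of degree $p$}\label{sec:hyper}

We fix a prime $p<n$ and a smooth hypersurface $V=\{P=0\}\subset\CP^{n-1}$ of degree $p$. It is connected and simply connected: for $n=3$ it is a conic, and for $n\geq4$ this is the Lefschetz theorem. We put $Y:=\wp^{-1}(V)$.

\subsection{The complement of the skeleton}

Let $\mathbb D\subset\C$ be the open unit disk, with coordinate $\zeta=|\zeta|e^{2\pi i\vartheta}$. On $Y\times\mathbb D$ consider the contact form
\[
\beta:=(1-|\zeta|^2)\,\alpha|_Y+\tfrac1p|\zeta|^2d\vartheta\,.
\]
Its Reeb flow is
\begin{equation}\label{eq:reeb}
t\cdot(x,\zeta)=(e^{2\pi it}x,e^{2\pi ipt}\zeta)\,.
\end{equation}
The quotient by this flow, with the form induced by $d\beta$, is the standard symplectic disk bundle over $V$. It is modelled on the normal bundle $\mathcal O(p)|_V$ and has fibers of area $\frac1p$.

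We use the following theorem of Biran \cite[Theorem 1.A]{Bir01}. There is a compact set $\Delta\subset\CP^{n-1}\setminus V$, the skeleton, such that $\CP^{n-1}\setminus\Delta$ is symplectomorphic to this disk bundle, with $V$ corresponding to the zero section. Over a simply connected base, a circle bundle with connection is determined by its curvature. So we may identify
\[
\big(S\setminus\wp^{-1}(\Delta),\alpha\big)=(Y\times\mathbb D,\beta)\,,
\]
compatibly with the circle actions.

\begin{lem}\label{lem:displace}
Every compact subset of $Y\times\mathbb D$ is displaced by an element of $\GG_p$.
\end{lem}
\begin{proof}
In the coordinate $\xi=\zeta/\sqrt{1-|\zeta|^2}\in\C$ we have
\[
\frac{\beta}{1-|\zeta|^2}=\alpha|_Y+\tfrac1p|\xi|^2d\vartheta\,.
\]
For this contact form on $Y\times\C$, the flow of a contact Hamiltonian depending only on $\xi$ covers a Hamiltonian flow of the plane. A suitable compactly supported function therefore displaces any given compact set. By \eqref{eq:reeb}, the group $\Z_p$ acts trivially on $\xi$. So the flow is $\Z_p$-equivariant, and it extends by the identity to $S$.
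\end{proof}

For a prime $q\neq p$, the group $\Z_q$ rotates $\xi$ and this argument fails. Instead we have the following.

\begin{lem}\label{lem:torsion}
If $q\neq p$ is prime, then $\ind_q(\{P\neq0\})\leq1$.
\end{lem}
\begin{proof}
On $\{P\neq0\}/\Z_q$, the polynomial $P$ trivializes the $p$-th power of the line bundle with Euler class $u$. Hence $pu=0$, and $p$ is invertible in $\F_q$.
\end{proof}

Let $s:S\to[0,1]$ equal $1-|\zeta|^2$ on $Y\times\mathbb D$ and $0$ on $\wp^{-1}(\Delta)$. For a smooth function $\chi:[0,1]\to\R$ which is constant near $0$, let $g_\chi$ be generated by the contact Hamiltonian $\frac1p\chi(s)$. These flows preserve $\alpha$ and commute with the circle action, so $g_\chi\in\GG_m$ for every $m$. They satisfy $g_{\chi_1+\chi_2}=g_{\chi_1}g_{\chi_2}$, and $g_b=R_{b/p}$ for a constant $b$.

The Hamiltonian $s/p$ generates $(x,\zeta)\mapsto(e^{2\pi it/p}x,\zeta)$. It follows that the endpoint of $g_\chi$ is
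\begin{equation}\label{eq:flow}
(x,\zeta)\longmapsto\big(e^{2\pi i(c+\chi'(s))/p}x,\;e^{2\pi ic}\zeta\big)\,,\qquad c:=\chi(s)-s\chi'(s)\,.
\end{equation}
Near $\wp^{-1}(\Delta)$ it is $R_{\chi(0)/p}$. Therefore $g_\chi$ is regular if the following two conditions hold.
\begin{enumerate}[(i)]
\item $\chi(1)\notin p\Z$.
\item There is no $s\in[0,1)$ for which $\chi'(s)$ and $\chi(s)-s\chi'(s)$ are both integers.
\end{enumerate}
Condition (ii) alone excludes fixed points outside $Y$.

\subsection{Wall crossing}

Fix a smooth function $\kappa:[0,1]\to[0,1]$ equal to $1$ on $[0,\frac13]$ and to $0$ on $[\frac23,1]$. Fix $\varepsilon\in(0,\frac18)$ so small that $2\varepsilon|\kappa'|<\frac12$ and that $g_{2\varepsilon\kappa}$ can be represented with a single step.

Given an integer $\ell\geq1$, choose $\delta\in(0,\frac13)$ with $p\ell\delta<\varepsilon$. Let $\sigma:[0,1]\to\R$ be smooth and convex, constant near $0$, and equal to $s$ for $s\geq\delta$. Then $0\leq\sigma-s\sigma'\leq\delta$. For $b\in\R$ and $0\leq T\leq p\ell$ we set
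\[
g(b,T):=g_{b+T\sigma}\,.
\]
By conditions (i) and (ii),
\begin{equation}\label{eq:regular}
g(b,T)\text{ is regular if }\ \mathrm{dist}(b,\Z)\geq\varepsilon\ \text{ and }\ b+T\notin p\Z\,.
\end{equation}
So the index can only change near the walls $b\in\Z$ or on the walls $b+T\in p\Z$. We first bound the change at walls of the first kind.

\begin{lem}\label{lem:wall}
Let $q\neq p$ be prime, $b\in\Z$, and $T\in\Z+\frac12$. Then
\[
\nu_q(g(b+\varepsilon,T))\leq\nu_q(g(b-\varepsilon,T))+1\,.
\]
\end{lem}
\begin{proof}
The element $g_{2\varepsilon\kappa}$ consists of one step and is the identity on $\{P=0\}$. By \eqref{eq:f}, its function vanishes there. Lemma \ref{lem:torsion} gives $\nu_q(g_{2\varepsilon\kappa})\leq1$. For $\tau\in[0,1]$, put
\[
\chi_\tau:=b-\varepsilon+T\sigma+2\varepsilon\big(\tau+(1-\tau)\kappa\big)\,.
\]
On $[0,\frac13]$ we have $\chi_\tau=b+\varepsilon+T\sigma$, so $\chi_\tau-s\chi_\tau'\notin\Z$. On $[\frac13,1]$ we have $|\chi_\tau'-T|<\frac12$, so $\chi_\tau'\notin\Z$. Finally $|\chi_\tau(1)-b-T|\leq\varepsilon$, so $\chi_\tau(1)\notin\Z$. Thus every $g_{\chi_\tau}$ is regular. This path joins $g_{2\varepsilon\kappa}\,g(b-\varepsilon,T)$ to $g(b+\varepsilon,T)$. The claim follows from Proposition \ref{prop:nu}.(a) and (b).
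\end{proof}

\begin{prop}\label{prop:separate}
The element $g_\ell:=g(\frac12,p\ell-\frac12)$ has the following properties, where $q$ and $q'$ are any primes different from $p$.
\begin{enumerate}[(a)]
\item $0\leq\mu_p(g_\ell)\leq n$.
\item $\mu_q(g_\ell)\geq(n-p)(\ell-1)-1$.
\item $|\mu_q(g_\ell)-\mu_{q'}(g_\ell)|\leq2n$.
\end{enumerate}
\end{prop}
\begin{proof}
Put $T_j=pj-\frac12$ for $1\leq j\leq\ell$. The element $g_\ell$ is the product of two commuting factors. The first is $R_a$ with $a=\frac1p(\frac12+T_\ell\sigma(0))\in(0,1)$. The second is generated by a Hamiltonian with compact support in $Y\times\mathbb D$. By Lemma \ref{lem:displace} and Proposition \ref{prop:mu}.(b), $\mu_p$ vanishes on the second factor. Hence $\mu_p(g_\ell)=na$, which proves (a).

For (b), consider the jumps at walls of the second kind,
\[
I_j:=\nu_q\big(g(\tfrac12+\varepsilon,T_j)\big)-\nu_q\big(g(\tfrac12-\varepsilon,T_j)\big)\,.
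\]
Keep $T=T_j$ and increase $b$ from $\frac12-\varepsilon$ to $\frac12-\varepsilon+p$. This multiplies $g(b,T)$ by $R_1$, so $\nu_q$ increases by exactly $n$. By \eqref{eq:regular}, the only changes are the jump $I_j$ and the changes across $b=1,\dots,p$. Each of the latter is at most $1$ by Lemma \ref{lem:wall}. Therefore
\begin{equation}\label{eq:jump}
I_j\geq n-p>0\,.
\end{equation}

By \eqref{eq:regular} again, the segment in the $(b,T)$-plane from $(\frac12+\varepsilon,T_j)$ to $(\frac12-\varepsilon,T_{j+1})$ consists of regular elements. So does the segment from $(\frac12,0)$ to $(\frac12-\varepsilon,T_1)$, and $\nu_q(g(\frac12,0))=n$. With Proposition \ref{prop:nu}.(a) we obtain
\[
\nu_q(g_\ell)=\nu_q\big(g(\tfrac12-\varepsilon,T_\ell)\big)=n+\sum_{j<\ell}I_j\geq n+(n-p)(\ell-1)\,.
\]
Now (b) follows from \eqref{eq:mu}.

For (c), we apply Lemma \ref{lem:clean} in $\GG_{qq'}$. The element $g_\ell$ satisfies condition (ii), so it has no fixed points on $S\setminus Y$. By \eqref{eq:flow}, near $Y$ it is the map $(x,\zeta)\mapsto(x,-\zeta)$. So its fixed point set is clean, with $C=Y$ connected. For small $\eta>0$ we have $\nu_q(R_\eta g_\ell)-\n\nu_q(g_\ell)=I_\ell$, which is positive by \eqref{eq:jump}. The same holds for $q'$. Hence $|\nu_q(g_\ell)-\nu_{q'}(g_\ell)|\leq n-1$, and \eqref{eq:mu} gives (c).
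\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}.(d)]
Suppose that $\sum_pc_p\theta_{q,p}=0$, where $p$ runs over the prime divisors of $m$ with $p<\min\{n,q\}$. Fix one such $p$, and let $\varphi_\ell\in\Cont(\Sigma_m)$ be the image of the element $g_\ell$ built from a hypersurface of degree $p$. By Proposition \ref{prop:separate}, $\theta_{q,p}(\varphi_\ell)\to\infty$ as $\ell\to\infty$, while $|\theta_{q,p'}(\varphi_\ell)|\leq2n$ for $p'\neq p$. Hence $c_p=0$.
\end{proof}

\section{Example: $S^5/\Z_6$}

Let $n=3$, $m=6$, and $p=2$. We take the conic $V=\{z_1^2+z_2^2+z_3^2=0\}$, whose skeleton is $\mathbb{RP}^2$, see \cite{Bir01}. Compact sets in the complement of $\wp^{-1}(\mathbb{RP}^2)$ are displaceable $\Z_2$-equivariantly, so $\mu_2(g_\ell)\leq3$.

With coefficients in $\F_3$, the index gains $3$ over one Reeb period. The two walls of the first kind account for at most $1$ each, so the wall belonging to the conic accounts for at least $1$. On the way to $g_\ell$ we cross such a wall $\ell-1$ times, which gives $\mu_3(g_\ell)\geq\ell-2$. Thus
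\[
\theta_{3,2}(\varphi_\ell)\geq\ell-5\,.
\]
In particular, the commutator length of $\varphi_6^k$ grows linearly in $k$, even when commutators of contact homeomorphisms in $\overline{\Cont}(\Sigma_6)$ are allowed.

\end{document}
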